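\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.9cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate,1]{label={(\arabic*)}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{setup}[thm]{Setup}
\newtheorem{notn}[thm]{Notation}
\newtheorem{question}[thm]{Question}
\newtheorem{remark}[thm]{Remark}

\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bl}{Bl}

\begin{document}
\title{\textbf{Smooth complete threefolds without\\ small projective models}}
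\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a smooth complete complex threefold that is not isomorphic in codimension one to any projective variety, or even to any K\"ahler space. This gives a negative answer to Koll\'ar's problem on projectivization by flips, flops and anti-flips. We also exhibit a rational Moishezon threefold that cannot be made projective even when divisors may be contracted. Both results extend to all higher dimensions.
\end{abstract}

\tableofcontents

\section{Introduction}

Our subject is how far a complete variety can be from a projective one. Every smooth proper algebraic space over $\mathbb C$ becomes projective after a sequence of blow-ups \cite{Moi66}, at the price of acquiring new divisors. In 1991 Koll\'ar asked whether this price can be avoided. We state his problem for smooth threefolds.

\begin{question}[{\cite[5.2.2]{Kol91}, see also \cite[Problem 1.2]{FS24}}]\label{q:kollar}
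Let $X$ be a smooth proper algebraic threefold. Can $X$ be made projective by a finite sequence of flips, flops and anti-flips?
\end{question}

Each of these operations is an isomorphism in codimension one. A positive answer would therefore produce a \emph{small projective model} of $X$, that is, a projective variety isomorphic to $X$ in codimension one.

There is considerable evidence for a positive answer. Hironaka's non-projective complete variety \cite[App.~B, Ex.~3.4.1]{Har77} becomes projective after one flop, and flops suffice whenever $K_X$ is nef \cite[\S5.2]{Kol91}. Moreover, non-projectivity of a smooth proper algebraic space is always witnessed by a rational curve \cite{Sho97,VP21}, and the same holds for the failure of the K\"ahler property in Fujiki's class $\mathcal C$ \cite{HLX26}. Recently Fujino and Sato obtained a positive answer for all complete $\mathbb Q$-factorial toric threefolds \cite{FS26a}.

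We show that the answer is nevertheless negative, whatever singularities are allowed along the way.

\paragraph{Varieties without small projective models.}
Our first example is a scheme, and it maps birationally onto a smooth projective threefold.

\begin{thm}[see Theorem \ref{thm:scheme} for a more precise statement]\label{thm:intro1}
There is a smooth complete variety $X$ of dimension $3$ and Picard number $3$ such that, for every $n\ge0$, the product $X\times\PP^n$ is not isomorphic in codimension one to any projective variety, nor to any normal compact K\"ahler space. One can take $X$ birational to a cubic threefold, to a Calabi--Yau threefold, or to a threefold with ample canonical bundle.
\end{thm}

As in Hironaka's example, $X$ is obtained by blowing up two curves in different orders at different points. At the decisive points, the curve blown up first is smooth and the other has eleven branches. The twelve tangent directions lie on a plane cubic.

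\paragraph{Contracting divisors.}
One might hope to rescue Question \ref{q:kollar} by also allowing divisorial contractions. If $X$ is not uniruled, then the map to a projective minimal model is indeed a birational contraction. In general, this weaker statement fails as well.

\begin{thm}[see Theorem \ref{thm:conic}]\label{thm:intro2}
There is a smooth rational Moishezon threefold $X$ of Picard number $2$ such that, for every $n\ge 0$, the product $X\times\PP^n$ admits no birational contraction to a normal compact K\"ahler space. In particular, no big line bundle on $X$ has a finitely generated section ring.
\end{thm}

Both theorems follow from one obstruction, Theorem \ref{thm:obstruction}. We find a divisor over $X$ which is a ruled surface $\PP(\cO_C\oplus\mathcal L)$, with $C$ an elliptic curve and $\mathcal L$ non-torsion of degree zero. A K\"ahler model would have to contract this surface along a family of curves disjoint from its two distinguished sections, and there is no such family. The main difficulty is global. We assume no relation between the hypothetical model and the morphisms defined on $X$, so we must exclude every class on $X$ that could come from it. We do so by controlling all these classes through their restriction to a single very negative divisor $G\subset X$.

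\paragraph{Relation to earlier work.}
Small projective models exist for complete toric varieties \cite{FS24} and for complete $\mathbb Q$-factorial weak Mori dream spaces \cite{Ros26}. The closest negative result that we know is \cite{FS26b}, which gives smooth complete toric varieties of dimension at least five that no sequence of flips, flops and anti-flips makes projective. Being toric, those varieties do have small projective models. Our examples have none, and they occur in dimension three, the dimension of Question \ref{q:kollar}. This is optimal, since smooth proper surfaces are projective.

The device of varying the order of blow-ups, including its use for the branches of a single curve, is due to Hironaka \cite[App.~B, Ex.~3.4.1, 3.4.2]{Har77}. The use of non-torsion line bundles on elliptic curves to defeat finite generation goes back to Rees \cite{Ree58} and Zariski \cite{Zar62}; see also \cite{Cut88}. Roberts \cite{Rob85}, building on Nagata's work, used space curves with many branches through a point to obtain non-Noetherian symbolic Rees algebras.

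\paragraph{Notation and conventions.}
The ground field is $\mathbb C$. Varieties are schemes, and we identify proper algebraic spaces with Moishezon spaces \cite{Art70}. A \emph{birational contraction} is a bimeromorphic map of normal compact spaces whose inverse contracts no divisor. A \emph{K\"ahler space} is a normal compact complex space with a form locally given by $i\partial\bar\partial$ of a smooth strictly plurisubharmonic function. Normal projective varieties are K\"ahler spaces.

All our smooth ambient spaces $V$ satisfy $H^1(\cO_V)=H^2(\cO_V)=0$, and we set $N^1(V):=\Pic(V)\otimes\RR=H^2(V,\RR)$. For a birational contraction between two such spaces, the exceptional prime divisors form a basis of the kernel of the pushforward on $N^1$. We write $\equiv$ for numerical equivalence, and we often omit pullbacks from the notation.

\section{An obstruction to K\"ahler models}

This section attaches a cone $\cK\subset N^1(X)$ to a suitable curve on a projective model of $X$ (Definition \ref{defn:K}). We then prove that a class which lies in $\cK$, and stays there after a specific perturbation, cannot come from a K\"ahler space (Theorem \ref{thm:obstruction}).

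\subsection{The cone \texorpdfstring{$\cK$}{K}}

\begin{setup}\label{setup}
Let $X$ be a smooth proper algebraic space of dimension three with $H^1(\cO_X)=H^2(\cO_X)=0$. Let $\phi:W\dashrightarrow X$ be a birational contraction from a smooth projective threefold. Let $F,G\subset W$ be prime divisors whose scheme-theoretic intersection is a smooth irreducible curve $C$. We assume:
\begin{enumerate}
\item $F$ is $\phi$-exceptional, and no other $\phi$-exceptional prime divisor meets $C$;
\item $F\cdot C=G\cdot C<0$;
\item the line bundle $\cO_C(F-G)$ is not torsion.
\end{enumerate}
We denote by $G_X$ the prime divisor $\phi_*G$.
\end{setup}

\begin{defn}\label{defn:K}
An \emph{admissible model} is a smooth projective threefold $W'$ with a birational morphism to $W$ that is an isomorphism over a neighborhood of $C$. We let $\cK\subset N^1(X)$ be the set of pushforwards of nef classes $Q$ on admissible models that satisfy $Q\cdot C=0$.
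\end{defn}

\begin{remark}\label{rem:models}
Suppose that $V$ is a projective variety and $W\dashrightarrow V$ is a birational map defined near $C$. Resolving the closure of its graph gives an admissible model that dominates $V$. In particular, any two admissible models are dominated by a third, so $\cK$ is a convex cone. Setup \ref{setup} persists on every admissible model.
\end{remark}

\begin{construction}\label{constr:A}
Let $n\ge0$, and let $\psi:X\times\PP^n\dashrightarrow X'$ be a birational contraction to a K\"ahler space $(X',\omega)$. Choose a smooth projective variety $\cU$ with compatible birational morphisms to $W\times\PP^n$, $X\times\PP^n$ and $X'$, and call the last one $q$. The class $\cP:=q^*[\omega]\in N^1(\cU)$ is nef. Write its pushforward to $X\times\PP^n$ as
\[ A+jh,\qquad A\in N^1(X),\quad j\in\RR, \]
where $h$ is the hyperplane class, and $j=0$ if $n=0$. A general line in a general $\{x\}\times\PP^n$ lies in the locus over which $\cU\to X\times\PP^n$ is an isomorphism, so $j\ge0$. The class $A$ does not depend on $\cU$, and we call it \emph{the class induced by $\psi$}.

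Let $U$ be a general fiber of $\cU\to\PP^n$ and set $P:=\cP|_U$. Then $U$ is a smooth projective threefold mapping birationally to $W$ and $X$, the map $q|_U$ is generically finite onto its image, and $P$ pushes forward to $A$. Since $\omega$ is K\"ahler, an irreducible curve $\gamma\subset U$ is contracted by $q$ if and only if $P\cdot\gamma=0$. Likewise, an irreducible surface $S\subset U$ has $\dim q(S)<2$ if and only if $P^2\cdot S=0$.
\end{construction}

\subsection{The obstruction}

\begin{thm}\label{thm:obstruction}
In Setup \ref{setup}, let $A$ be the class induced by a birational contraction from $X\times\PP^n$ to a K\"ahler space. Then there is no $\epsilon>0$ for which both $A$ and $A-\epsilon G_X$ lie in $\cK$.
\end{thm}

\begin{proof}
Suppose otherwise. After replacing $W$ by an admissible model, we have nef classes $Q,Q'$ on $W$ with
\[ \phi_*Q=A,\qquad \phi_*Q'=A-\epsilon G_X,\qquad Q\cdot C=Q'\cdot C=0. \]
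The class $Q-Q'-\epsilon G$ is represented by a $\phi$-exceptional $\RR$-divisor. Intersecting with $C$ and using (1) and (2) of Setup \ref{setup}, we find
\begin{equation}\label{eq:QQ}
Q-Q'\equiv\epsilon(G-F)+R,
\end{equation}
where $R$ is $\phi$-exceptional and disjoint from $C$.

Let $W^\sharp:=\Bl_CW$, with exceptional divisor $D$. The strict transforms $F^\sharp,G^\sharp$ are disjoint and cut out two sections of the ruled surface $D\to C$. Put $c:=-F\cdot C=-G\cdot C>0$, and let $\ell$ be the class of a ruling. Both sections have the numerical class
\[ \xi:=-D|_D-c\ell. \]
Hence $\xi^2=0$, the class $\xi$ is nef, and $D|_D\cdot\xi=-c$. In Construction \ref{constr:A} we take $\cU$ to dominate $W^\sharp\times\PP^n$. Let $\nu:U\to W^\sharp$ be the induced morphism, and let $\widetilde D$ be a resolution of the strict transform of $D$ in $U$.

\medskip\noindent\textbf{Step 1. We have $P\equiv Q+N$, where $N$ is effective and exceptional over $X$, and $N\ge\epsilon\nu^*F^\sharp$ over a neighborhood of $C$.}

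The classes $\cP$ and $Q+jh$ have the same pushforward to $X\times\PP^n$. Thus $\cP\equiv Q+jh+\cN$ for an $\RR$-divisor $\cN$ that is exceptional over $X\times\PP^n$. By \eqref{eq:QQ} we also have $\cP\equiv Q'+jh+\cN'$, where $\cN'$ is the sum of $\cN$ and the pullback of $\epsilon(G-F)+R$. The pushforwards of $\cN$ and $\cN'$ to $X\times\PP^n$ are $0$ and $\epsilon(G_X\times\PP^n)$. As $\psi$ is a birational contraction, $q_*\cN$ and $q_*\cN'$ are effective.

Now $\cP$ has degree zero on $q$-contracted curves, while $Q+jh$ and $Q'+jh$ are nef. Lemma \ref{lem:negativity} therefore gives $\cN\ge0$ and $\cN'\ge0$. Set $N:=\cN|_U$. Over the complement of the support of $R$ we obtain both $N\ge0$ and $N\ge\epsilon\nu^*(F^\sharp-G^\sharp)$. The claim follows because $F^\sharp\cap G^\sharp=\emptyset$.

\medskip\noindent\textbf{Step 2. The coefficient of $D$ in $\nu_*N$ is zero, and $P|_{\widetilde D}\cdot\xi=0$.}

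By Setup \ref{setup}(1), near $D$ we have $\nu_*N=\alpha F^\sharp+\beta D$ with $\alpha,\beta\ge0$. Also $Q|_D\equiv0$, since $Q\cdot C=0$. Lemma \ref{lem:restriction} yields
\[ 0\le P|_{\widetilde D}\cdot\xi\le(\nu_*P)|_D\cdot\xi=\alpha\,\xi^2+\beta\,D|_D\cdot\xi=-c\beta, \]
which proves both assertions.

\medskip\noindent\textbf{Step 3. The image of $\widetilde D$ in $X'$ is a curve.}

By Step 2, the divisor $N$ can be pulled back to $\widetilde D$. By Step 1, the result is a nonzero effective divisor numerically equivalent to $P|_{\widetilde D}$. So $P|_{\widetilde D}$ and $\xi$ are nonzero nef classes with zero intersection. The Hodge index theorem gives $P|_{\widetilde D}\equiv\lambda\xi$ with $\lambda>0$. This class is nonzero and has square zero, so the image of $\widetilde D$ is neither a point nor a surface.

\medskip\noindent\textbf{Step 4. The line bundle $\cO_C(F-G)$ is torsion.}

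By Step 3, a general point of $\widetilde D$ lies on an irreducible curve that is contracted in $X'$. Its image $\gamma\subset D$ is a curve with $\xi\cdot\gamma=0$, distinct from the two sections. Hence $\gamma$ is disjoint from $F^\sharp$ and $G^\sharp$, and it dominates $C$ because $\xi\cdot\ell=1$. The pullback of $\cO_C(F-G)$ to $\gamma$ is $\cO_\gamma(F^\sharp-G^\sharp)\cong\cO_\gamma$. Taking the norm from the normalization of $\gamma$ shows that $\cO_C(F-G)$ is torsion. This contradicts Setup \ref{setup}(3).
\end{proof}

\section{A conic bundle without projective contractions}

We first prove Theorem \ref{thm:intro2}, where the numerical part is short. We write down a projective conic bundle $W$ over the blow-up of $\PP^2$ at a point (Lemma \ref{lem:conicW}). We then replace the surface lying over the exceptional curve by a curve (Proposition \ref{prop:surgery}).

\subsection{The projective model}

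\begin{construction}\label{constr:conic}
Take an elliptic curve $C$ and two line bundles of degree two whose difference is not torsion. They embed $C$ in $\PP^1\times\PP^1$ as the zero locus of a form $f(x_0,x_1;y_0,y_1)$ of bidegree $(2,2)$, and $\cO_C(1,-1)$ is not torsion.

Let $S\to\PP^2$ be the blow-up of a point $o$, with exceptional curve $e$. Let $L$ be the class of a line, and let $M=L-e$ be the fiber class of the ruling $[x_0:x_1]:S\to\PP^1$. Choose a general section $\delta$ of the very ample class $6M+2L$. Consider the split $\PP^2$-bundle over $S$ with fiber coordinates $y_0,y_1$ of tautological class $\eta$ and $w$ of class $\eta-2M-L$. Inside it we define
\[ W:=\{\,f(x_0,x_1;y_0,y_1)=\delta w^2\,\}. \]
Let $F\subset W$ be the preimage of $e$, and let $G:=W\cap\{w=0\}\cong C\times_{\PP^1}S$.
\end{construction}

The map $W\to S$ is a conic bundle. Its discriminant $\Delta$ is the union of $\Delta_0:=\{\delta=0\}$ and the four rulings over the branch points of the first projection $C\to\PP^1$. As $\delta$ is general, $\Delta_0$ is smooth and irreducible, $\Delta$ is nodal, and $\Delta$ meets $e$ transversally in ten distinct points.

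The surface $G$ is a $\PP^1$-bundle over $C$, and $F\cap G$ is a section, which we identify with $C$. We have
\begin{equation}\label{eq:conicclasses}
F\sim L-M,\qquad G\sim\eta-2M-L,\qquad(\eta-M)|_G\equiv0.
\end{equation}
The last relation holds because $(\eta-M)|_G$ is the pullback of $\cO_C(-1,1)$.

\begin{lemma}\label{lem:conicW}
The threefold $W$ is smooth and rational, and $G,L,F$ form a basis of $N^1(W)$. Moreover $F\cdot C=G\cdot C=-2$ and $\cO_C(F-G)\cong\cO_C(1,-1)$.
\end{lemma}

\begin{proof}
The threefold $W$ is smooth along its smooth Cartier divisor $G$. At a singular point in the chart $w=1$ we would have $\partial f/\partial y_0=\partial f/\partial y_1=0$, hence $f=\delta=0$, and the differentials of $f$ and $\delta$ along $S$ would agree. If $y_0=y_1=0$, this contradicts the smoothness of $\Delta_0$. Otherwise the point lies over one of the four rulings in $\Delta$, and it contradicts the transversality of that ruling with $\Delta_0$.

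Since $\delta$ has degree two on the rulings, the generic fiber of $W\to\PP^1$ is birational to a smooth quadric surface. So $W$ is rational by Tsen's theorem.

Over a component of $\Delta$, the two lines of the conic are parameterized by a double cover. For $\Delta_0$ it is $\Delta_0\times_{\PP^1}C$, and for a ruling it is given by $\sqrt\delta$. In both cases it ramifies at the nodes of $\Delta$, so it is irreducible. Hence every prime divisor of $S$ has irreducible preimage, which gives the stated basis. Finally, $L|_C$ is trivial, so \eqref{eq:conicclasses} gives $\cO_C(F)\cong\cO_C(-1,0)$ and $\cO_C(G)\cong\cO_C(-2,1)$.
\end{proof}

\subsection{Removing the divisor \texorpdfstring{$F$}{F}}

\begin{prop}\label{prop:surgery}
There are a smooth Moishezon threefold $X$ and a birational contraction $\phi:W\dashrightarrow X$ whose only exceptional prime divisor is $F$.
\end{prop}

\begin{proof}
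Let $\BB\subset\PP^2$ be a small ball around $o$, with preimage $\widetilde\BB\subset S$. Then $\Delta\cap\widetilde\BB$ consists of ten disjoint discs. They map isomorphically onto smooth discs $B_1,\dots,B_{10}\subset\BB$ that meet only at $o$.

Over each disc the conics have rank two. So the preimage of the disc in $W$ is a union of two $\PP^1$-bundles, each with normal bundle of degree $-1$ on its fibers. Blow down one of the two over each disc \cite{FN71}. This presents $W|_{\widetilde\BB}$ as the blow-up of a smooth $\PP^1$-fibration over $\widetilde\BB$ along sections over the ten discs.

We have $H^2(\widetilde\BB,\cO)=0$ and $H^3(\widetilde\BB,\mathbb Z)=0$, so $H^2(\widetilde\BB,\cO^*)=0$. The fibration is therefore $\PP(\mathcal E)$ for a vector bundle $\mathcal E$. The reflexive hull of the pushforward of $\mathcal E$ to $\BB$ is locally free, and it is trivial after shrinking $\BB$. We obtain a bimeromorphic map $\PP(\mathcal E)\dashrightarrow\BB\times\PP^1$ that is an isomorphism over $\BB\setminus\{o\}$. It carries our sections to meromorphic, hence holomorphic, maps $B_i\to\PP^1$.

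Blow up $\BB\times\PP^1$ along the graph of the first of these maps, then along the strict transform of the graph of the second, and so on. Each center is a smooth curve with exactly one point over $o$. The result is thus a manifold, proper over $\BB$, whose fiber over $o$ is a curve. Over $\BB\setminus\{o\}$ the centers are disjoint, so there it agrees with $W$. Gluing it to $W\setminus F$ gives a compact manifold $X$, bimeromorphic to $W$, in which the complement of $W\setminus F$ is a curve.
\end{proof}

\begin{thm}\label{thm:conic}
The threefold $X$ of Proposition \ref{prop:surgery} is rational of Picard number two. For every $n\ge0$, there is no birational contraction from $X\times\PP^n$ to a K\"ahler space. No big line bundle on $X$ has a finitely generated section ring.
\end{thm}

\begin{proof}
By Lemma \ref{lem:conicW} and Proposition \ref{prop:surgery}, $X$ is rational, $N^1(X)$ has basis $G_X,L$, and we are in Setup \ref{setup}.

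The class $L$ is nef and $L\cdot C=0$. The class $G+M+L$ is numerically trivial on $G$ by \eqref{eq:conicclasses}, so it is nef by Lemma \ref{lem:nef} and has degree zero on $C$. As $\phi_*M=L$, we get
\[ L\in\cK,\qquad G_X+2L\in\cK. \]

Suppose that a birational contraction as in the statement exists. Let $A=aG_X+bL$ be the induced class, and let $P$ be as in Construction \ref{constr:A}. The degree of $P$ on a general conic is $2a$, so $a>0$. The pushforward of $P$ to $W$ is $aG+bL-dF$ for some $d\in\RR$. On $G$ we have $G|_G\equiv-M-L$, $L^2=L\cdot M=2$ and $L\cdot F=0$. Lemma \ref{lem:restriction} gives
\[ 0\le(aG+bL-dF)|_G\cdot L=2(b-2a). \]
Therefore $A=a(G_X+2L)+(b-2a)L$ and $A-aG_X=bL$ both lie in $\cK$. This contradicts Theorem \ref{thm:obstruction}.

For the last assertion we use a standard argument (cf.\ \cite[\S1]{HK00}). Suppose that a big line bundle has a finitely generated section ring, and let $X'$ be its $\mathrm{Proj}$, a normal projective variety. On a common resolution $U$ of $X$ and $X'$, a suitable power of the line bundle is $P+N$. Here $P$ is the pullback of an ample divisor on $X'$, and $mN$ is the fixed part of $|m(P+N)|$ for all $m>0$. If $E$ is a prime divisor exceptional over $X$, then $h^0(mP+E)=h^0(mP)$ for all $m>0$, so $E$ is also exceptional over $X'$. Thus $X\dashrightarrow X'$ is a birational contraction, which we have just excluded.
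\end{proof}

\section{A complete variety without small projective models}

We now prove Theorem \ref{thm:intro1}; the notation is independent of the previous section. After building $X$ (Construction \ref{constr:X}), we exhibit a polyhedral subcone of $\cK$ (Proposition \ref{prop:lower}). We then show that the inequalities defining this subcone hold, up to symmetry, for every induced class (Proposition \ref{prop:upper}).

\subsection{A surface with two sets of cone points}

Consider the smooth cubic threefold $Y_0$ and the surface $G_0\subset Y_0$ given in $\PP^4$ by
\begin{align*}
Y_0&=\{2x_0^3+x_1^3+x_2^3+x_3^3+x_4^3=0\},\\
G_0&=\{x_0^3+x_1^3+x_2^3=x_0^3+x_3^3+x_4^3=0\}.
\end{align*}
Let $Y$ be either $Y_0$ or the double cover of $Y_0$ branched along a general member of $|\cO_{Y_0}(2s)|$, with $s\ge1$. Let $H$ be the pullback of the hyperplane class. For the double cover we have $K_Y\sim(s-2)H$.

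In all cases $H^1(\cO_Y)=H^2(\cO_Y)=0$ and $N^1(Y)=\RR H$. Indeed, for the double cover, the Lefschetz theorem embeds $H^2(Y,\RR)$ in the cohomology of the ample ramification divisor. So the covering involution acts trivially on it.

Let $J_1,J_2\subset Y$ be the base schemes of the nets $[x_0:x_1:x_2]$ and $[x_0:x_3:x_4]$. They are finite, reduced, nonempty and disjoint. The preimage $G_Y\in|3H|$ of $G_0$ is smooth away from $J:=J_1\cup J_2$. At each point of $J$ it is, in local analytic coordinates on $Y$, the cone over the Fermat cubic $C_0\subset\PP^2$. Being connected and normal, $G_Y$ is irreducible.

\begin{notn}
Let $\widehat Y:=\Bl_JY$, with exceptional planes $F_p$ for $p\in J$. Let $G\subset\widehat Y$ be the strict transform of $G_Y$, which is smooth. We set
\[ C_p:=F_p\cap G,\qquad F_i:=\sum_{p\in J_i}F_p,\qquad C_i:=\sum_{p\in J_i}C_p\qquad(i=1,2). \]
The two nets define morphisms $\widehat Y\to\PP^2$ with hyperplane classes $H-F_i$. In particular these classes are nef. The morphisms restrict to $\pi_i:G\to C_0$, and we write $\gamma_i$ for the numerical class of a fiber of $\pi_i$. Thus $3\gamma_i\equiv H-C_i$.
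\end{notn}

For $p\in J_i$, the $i$-th net identifies $(F_p,C_p)$ with $(\PP^2,C_0)$. The other net contracts $C_p$ to a point of $C_0\cap\{x_0=0\}$. The map $G\to Y\times C_0\times C_0$ is a closed immersion.

Fix $e\in C_0\setminus\{x_0=0\}$ such that $\cO_{C_0}(1)(-3e)$ is not torsion. Let $\iota$ be the involution of $C_0$ defined by projection from $e$. Let $T$ be a general plane quintic with a point of multiplicity four at $e$. On $\Bl_e\PP^2$, its strict transform is a general member of a very ample linear system and is a section of the ruling. Therefore
\begin{equation}\label{eq:Sigma}
T|_{C_0}=4e+\Sigma,
\end{equation}
where $\Sigma$ consists of eleven distinct points, no two of which are collinear with $e$. By generality, $\Sigma$ avoids any prescribed finite set. We may thus assume that the $23$ points $e,\Sigma,\iota\Sigma$ are distinct and off $\{x_0=0\}$, and that $\pi_1,\pi_2$ are smooth over $\iota\Sigma$.

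\begin{lemma}\label{lem:curves}
For every sufficiently large integer $m\ge4$, there are smooth irreducible curves $Z_1,Z_2\subset G$, meeting transversally, with the following properties.
\begin{enumerate}
\item The divisor $Z_i|_{C_p}$ is $e$ if $p\in J_i$, and is $\Sigma$ if $p\in J\setminus J_i$.
\item We have $Z_1\equiv mH-\frac13C_1-\frac{11}3C_2$ and $Z_2\equiv mH-\frac{11}3C_1-\frac13C_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $H_0\in|H|$ missing $J$, and put $\Theta:=(m-4)H_0|_G+\pi_1^*e+\pi_2^*\Sigma$. This ample divisor has the restrictions and the numerical class required of $Z_1$. The class
\[ \Theta-C_1-C_2\sim(m-6)H+\pi_1^*\bigl(\cO_{C_0}(1)(e)\bigr)+\pi_2^*\bigl(\cO_{C_0}(1)(\Sigma)\bigr) \]
is very ample for large $m$. Let $Z_1$ be a general member of the linear system spanned by $\Theta$ and $C_1+C_2+|\Theta-C_1-C_2|$. It cuts out the same reduced divisor on $C_1+C_2$ as $\Theta$, so it is smooth along $C_1+C_2$. It is smooth elsewhere by Bertini's theorem, and it is connected because it is ample.

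Define $Z_2$ in the same way with the indices exchanged. The base points of its linear system are not on $Z_1$, so a general $Z_2$ is transversal to $Z_1$.
\end{proof}

\subsection{The threefolds \texorpdfstring{$X$ and $W$}{X and W}}

Let $\overline Z_i\subset Y$ be the image of $Z_i$. It is smooth away from $J\setminus J_i$, and at each point of $J_i$ it has tangent direction $e$. At each point of $J\setminus J_i$ it has eleven smooth branches, with tangent directions $\Sigma$.

\begin{construction}\label{constr:X}
Over $Y\setminus J_2$, blow up the smooth curve $\overline Z_1$. Since no two points of $\Sigma$ are collinear with $e$, this separates the branches of $\overline Z_2$. Its strict transform is therefore smooth, and we blow it up.

Over $Y\setminus\bigl((\overline Z_1\cap\overline Z_2)\setminus J_2\bigr)$, perform the two blow-ups in the opposite order. On the overlap of these two Zariski open sets the curves are disjoint, so the results glue. We obtain a smooth complete variety $X$ with a birational morphism to $Y$. It has exactly two exceptional prime divisors $E_1,E_2$, and $H,E_1,E_2$ form a basis of $N^1(X)$.
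\end{construction}

Let $W$ be the smooth projective threefold obtained from $\widehat Y$ by blowing up $Z_1$ and then the strict transform of $Z_2$. We again write $E_1,E_2$ for the resulting exceptional divisors, and $F_p$ for the transform of $F_p$. The strict transform of $G$ is isomorphic to $G$ and keeps its name. On $W$ we have
\begin{equation}\label{eq:G}
G\sim3H-3F_1-3F_2-E_1-E_2,\qquad E_i|_G=Z_i,\qquad F_p|_G=C_p.
\end{equation}
Each $F_p\subset W$ is the blow-up of $\PP^2$ at $e$ and $\Sigma$. The map $\phi:W\dashrightarrow X$ is a birational contraction whose exceptional prime divisors are the $F_p$.

\begin{lemma}
Fix $p_0\in J_2$. Then $F:=F_{p_0}$, $G$ and $C:=C_{p_0}$ satisfy Setup \ref{setup}.
\end{lemma}

\begin{proof}
Condition (1) holds because the $F_p$ are disjoint. We have $\cO_C(F)\cong\cO_{C_0}(-1)$, and \eqref{eq:G} gives $\cO_C(G)\cong\cO_{C_0}(3)(-e-\Sigma)$. Both have degree $-3$. By \eqref{eq:Sigma}, we get $\cO_C(F-G)\cong\cO_{C_0}(1)(-3e)$, which is not torsion.
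\end{proof}

\subsection{Classes in \texorpdfstring{$\cK$}{K}}

\begin{notn}
We use coordinates on $N^1(X)$ given by
\[ [t;a_1,a_2]:=\bigl(t+m(a_1+a_2)\bigr)H-a_1E_1-a_2E_2, \]
and we define
\[ \tau(a_1,a_2):=\max\Bigl\{0,\ \tfrac{11}{21}(a_1-4a_2),\ \tfrac13(2a_1-11a_2)\Bigr\}. \]
\end{notn}

\begin{prop}\label{prop:lower}
If $a_1\ge a_2\ge0$ and $t\ge\tau(a_1,a_2)$, then $[t;a_1,a_2]\in\cK$.
\end{prop}

\begin{proof}
The function $\tau$ is linear on each of the three sectors between the consecutive rays $(1,1)$, $(4,1)$, $(11,1)$, $(1,0)$. Clearly $H=[1;0,0]\in\cK$. By convexity, it remains to treat the four classes
\[ [0;1,1],\qquad[0;4,1],\qquad[\tfrac{11}3;11,1],\qquad[\tfrac23;1,0]. \]
For each of them we produce a nef lift by Lemma \ref{lem:nef}, and pull it back to an admissible model by Remark \ref{rem:models}. Restrictions to $G$ are computed from \eqref{eq:G} and Lemma \ref{lem:curves}(2).

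\medskip\noindent\textbf{Step 1. The class $[0;1,1]$.}

On $W$, the class $Q:=2mH-4F_1-4F_2-E_1-E_2$ satisfies $Q|_G\equiv0$. Moreover $Q-G=(2m-3)H-F_1-F_2$ is nef. Hence $Q$ is nef, and $Q\cdot C=0$.

\medskip\noindent\textbf{Step 2. The class $[\frac23;1,0]$.}

Let $V$ be the blow-up of $\Bl_{J_2}Y$ along the strict transform of $\overline Z_1$, which is smooth. Denote by $E$ its exceptional divisor, and by $G_V\sim3H-3F_2-E$ the strict transform of $G_Y$. There is a morphism $W\to V$ under which $E$ pulls back to $E_1+F_1$ and $G$ maps onto $G_V$. Put
\[ Q_1:=(m+\tfrac23)H-\tfrac{11}3F_2-E\in N^1(V). \]
Then $Q_1-G_V=(m-3)H+\frac23(H-F_2)$ is nef. So is $Q_1|_G\equiv\frac23(H-C_1)\equiv2\gamma_1$. Hence $Q_1$ is nef. It has degree zero on $C$, because $\pi_1$ contracts $C$.

\medskip\noindent\textbf{Step 3. The class $[0;4,1]$.}

On $W$, put $M:=5mH-5F_1-15F_2-4E_1-E_2$ and $S:=G+F_1$. Then
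\[ M-S=3Q_1+(2m-5)H-F_2 \]
is nef, and $M|_G\equiv0$. For $p\in J_1$, the class $M|_{F_p}$ is that of the strict transform $T_p\subset F_p$ of the quintic $T$. By \eqref{eq:Sigma}, the curve $T_p$ is disjoint from $C_p$. Thus $B:=\bigcup_{p\in J_1}T_p$ is a Cartier divisor on $S$, disjoint from $G$, with $M|_S-B\equiv0$. Lemma \ref{lem:nef} shows that $M-E_B$ is nef on $\Bl_BW$. This class has degree zero on $C$ and pushes forward to $[0;4,1]$.

\medskip\noindent\textbf{Step 4. The class $[\frac{11}3;11,1]$.}

Let $\Gamma:=\pi_1^*(\iota\Sigma)$. This is a reduced divisor on $G$ of class $11\gamma_1$, disjoint from $C_2$. Let $B\subset G_V$ be the reduced image of $Z_2+\Gamma$. We claim that $B$ is a Cartier divisor on $G_V$ whose pullback to $G$ is $Z_2+\Gamma$.

The map $G\to G_V$ is an isomorphism away from the fibers $f_p\cong\PP^1$ of $V\to Y$ over the points $p\in J_1$. On $C_p$ it is the projection $C_p\to f_p$ from $e$. In particular it is finite, so it is the normalization of $G_V$. It suffices to prove the claim at the common image $z\in f_p$ of $\sigma$ and $\iota\sigma$, for $\sigma\in\Sigma$.

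Choose analytic coordinates $u,v,w$ at $p$ such that $\overline Z_1=\{v=w=0\}$ and $z$ is the origin of the chart $w=rv$. In the coordinates $u,v,r$ we have $f_p=\{u=v=0\}$. The equation of $G_V$ is a quadratic form in $u,v$, with coefficients depending on $r$, plus terms in $(u,v)^3$. At $r=0$ the roots of this form are the distinct points $\sigma,\iota\sigma$. By the Morse lemma with parameters, there are coordinates $\alpha,\beta,r$ in which $G_V=\{\alpha\beta=0\}$ and $f_p=\{\alpha=\beta=0\}$.

The two sheets are the germs of $G$ at $\sigma$ and at $\iota\sigma$. The first contains a branch of $Z_2$ and the second a branch of $\Gamma$, both transversal to $f_p$. These branches are therefore graphs $\{\beta=0,\ r=g_1(\alpha)\}$ and $\{\alpha=0,\ r=g_2(\beta)\}$ with $g_1(0)=g_2(0)=0$. Their union is cut out on $G_V$ by $r-g_1(\alpha)-g_2(\beta)$, which proves the claim.

Now put $M:=(12m+\frac{11}3)H-\frac{122}3F_2-11E\in N^1(V)$. Then
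\[ M-G_V=10Q_1+(2m-6)H-F_2 \]
is nef, and
\[ M|_G-Z_2\equiv\tfrac{11}3(H-C_1)\equiv\Gamma. \]
So $M|_{G_V}-B\equiv0$, and $M-E_B$ is nef on $\Bl_BV$ by Lemma \ref{lem:nef}. Over a neighborhood of $J_2$ the variety $\Bl_BV$ coincides with $W$, and $(M-E_B)\cdot C=0$. The ideal of $B$ has order one along $E_2$ and order zero along every other prime divisor of $X$. Hence the resulting class on $X$ is $[\frac{11}3;11,1]$.
\end{proof}

\subsection{Inequalities for induced classes}

\begin{prop}\label{prop:upper}
Let $A=[t;a_1,a_2]$ be the class induced by a birational contraction $\psi$ from $X\times\PP^n$ to a K\"ahler space. Then $t\ge\tau(a_1,a_2)$. If $\psi$ does not contract $E_i\times\PP^n$, then $a_i>0$.
\end{prop}

\begin{proof}
Let $P$ be as in Construction \ref{constr:A}. Its pushforward to $W$ has the form
\[ P_W=\bigl(t+m(a_1+a_2)\bigr)H-a_1E_1-a_2E_2-\sum_{p\in J}d_pF_p. \]
We apply Lemma \ref{lem:restriction} to three kinds of surfaces.

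\medskip\noindent\textbf{The surfaces $E_i$.}
A general fiber of $E_i\to Z_i$ is nef on $E_i$ and has $P_W$-degree $a_i$. So $a_i$ is at least the $P$-degree of its strict transform. If $E_i\times\PP^n$ is not contracted, then neither is this curve, and its degree is positive.

\medskip\noindent\textbf{The surfaces $F_p$ with $p\in J_1$.}
Let $l$ be the class of a line on $F_p$, and let $\varepsilon_e$ and $\varepsilon_\sigma$, for $\sigma\in\Sigma$, be the exceptional curves. Then
\[ P_W|_{F_p}=d_p\,l-a_1\varepsilon_e-a_2\sum_\sigma\varepsilon_\sigma. \]
The class $l-\varepsilon_e$ is nef. The lines $\lambda_\sigma=l-\varepsilon_e-\varepsilon_\sigma$ are eleven disjoint $(-1)$-curves. The divisor
\[ C_p+\sum_\sigma\lambda_\sigma\sim14\,l-12\varepsilon_e-2\sum_\sigma\varepsilon_\sigma \]
has degree $8$ on $C_p$ and degree $0$ on each $\lambda_\sigma$, so it is nef as well. These two classes give
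\begin{equation}\label{eq:dp}
d_p\ge a_1,\qquad 7d_p\ge6a_1+11a_2.
\end{equation}

\medskip\noindent\textbf{The surface $G$.}
By Lemma \ref{lem:curves}(2), we have $P_W|_G\equiv tH-\sum_{p\in J}\delta_pC_p$ for some $\delta_p\in\RR$, and
\[ \delta_p=d_p-\tfrac13(a_1+11a_2)\qquad\text{for }p\in J_1. \]
Intersecting with $H$ gives $t\ge0$. Next, $C_p\cdot\gamma_1$ is $1$ for $p\in J_1$ and $0$ for $p\in J_2$, while $H\cdot\gamma_1=C_1\cdot\gamma_1=|J_1|$. Intersecting with $\gamma_1$ thus gives $\sum_{p\in J_1}(t-\delta_p)\ge0$. Hence $t\ge\delta_p$ for some $p\in J_1$. Finally, \eqref{eq:dp} says precisely that
\[ \delta_p\ge\tfrac13(2a_1-11a_2)\qquad\text{and}\qquad\delta_p\ge\tfrac{11}{21}(a_1-4a_2).\qedhere \]
\end{proof}

\subsection{Nonexistence of small models}

\begin{thm}\label{thm:scheme}
Let $X$ be as in Construction \ref{constr:X}, and let $n\ge0$. Every birational contraction from $X\times\PP^n$ to a K\"ahler space contracts $E_1\times\PP^n$ or $E_2\times\PP^n$.
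\end{thm}

\begin{proof}
Suppose that neither divisor is contracted, and let $A=[t;a_1,a_2]$ be the induced class. Exchanging the indices $1$ and $2$ in Construction \ref{constr:X} changes $X$ only in codimension two. This affects neither the statement nor the class $A$, so we may assume that $a_1\ge a_2$.

By Proposition \ref{prop:upper}, we have $a_2>0$ and $t\ge\tau(a_1,a_2)$. Proposition \ref{prop:lower} then gives $A\in\cK$. By \eqref{eq:G} we have $G_X=[3-2m;1,1]$, so
\[ A-a_2G_X=[\,t+(2m-3)a_2;\ a_1-a_2,\ 0\,]. \]
Moreover
\[ t+(2m-3)a_2\ \ge\ \tfrac13(2a_1-11a_2)+3a_2\ =\ \tfrac23(a_1-a_2)\ =\ \tau(a_1-a_2,0). \]
Thus $A-a_2G_X\in\cK$ too, contradicting Theorem \ref{thm:obstruction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro1}]
A small projective model may be replaced by its normalization, which is a K\"ahler space. An isomorphism in codimension one is a birational contraction that contracts no divisor, so Theorem \ref{thm:scheme} rules it out. The three birational types are obtained by taking $Y=Y_0$, the double cover with $s=2$, and a double cover with $s\ge3$.
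\end{proof}

\appendix
\section{Properties of nef classes}

We gather here the three facts about nef classes used above. The first is the negativity lemma. It is \'etale local on the target, so the usual statement for varieties implies the one for algebraic spaces.

\begin{lemma}[{\cite[Lem.~3.39]{KM98}, \cite[Lem.~3.6.2]{BCHM10}}]\label{lem:negativity}
Let $q:U\to V$ be a birational morphism from a smooth projective variety to a normal proper algebraic space. Let $N$ be an $\RR$-divisor on $U$ with non-positive degree on every $q$-contracted curve. If $q_*N$ is effective, then so is $N$.\qed
\end{lemma}

\begin{lemma}\label{lem:restriction}
Let $\nu:U\to V$ be a birational morphism of smooth projective threefolds, and let $P$ be a nef class on $U$. Let $S\subset V$ be a smooth irreducible surface, and let $\widetilde S$ be a resolution of its strict transform. Then every nef class $\xi$ on $S$ satisfies
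\[ (\nu_*P)|_S\cdot\xi\ \ge\ P|_{\widetilde S}\cdot\xi\ \ge\ 0. \]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:negativity}, the class $\nu^*\nu_*P-P$ is that of an effective $\nu$-exceptional divisor. Its support does not contain the strict transform of $S$, so its pullback to $\widetilde S$ is effective. Now intersect with $\xi$.
\end{proof}

\begin{lemma}\label{lem:nef}
Let $S$ be an effective divisor on a smooth projective variety $V$, and let $B\subset S$ be an effective Cartier divisor on $S$, possibly empty. Let $M$ be a class on $V$ such that $M-S$ and $M|_S-B$ are nef. Then $M-E_B$ is nef on $\Bl_BV$, where $E_B$ is the exceptional Cartier divisor.
\end{lemma}

\begin{proof}
Locally $S=\{f=0\}$ and $B=\{f=g=0\}$ for a regular sequence $f,g$. The blow-up is then $\{fz_1=gz_0\}\subset V\times\PP^1$. The effective Cartier divisor $S':=S-E_B$ is given by $z_0=0$. It maps isomorphically to $S$, and $E_B|_{S'}=B$. The class $M-E_B=(M-S)+S'$ has non-negative degree on irreducible curves not contained in $S'$. Its restriction to $S'$ is the nef class $M|_S-B$.
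\end{proof}

{\footnotesize
\begin{thebibliography}{BCHM10}
\bibitem[Art70]{Art70} M.~Artin, Algebraization of formal moduli II: Existence of modifications, \emph{Ann. of Math.} 91 (1970), 88--135.
\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, Existence of minimal models for varieties of log general type, \emph{J. Amer. Math. Soc.} 23 (2010), 405--468.
\bibitem[Cut88]{Cut88} S.~D.~Cutkosky, Weil divisors and symbolic algebras, \emph{Duke Math. J.} 57 (1988), 175--183.
\bibitem[FN71]{FN71} A.~Fujiki and S.~Nakano, Supplement to ``On the inverse of monoidal transformation'', \emph{Publ. Res. Inst. Math. Sci.} 7 (1971/72), 637--644.
\bibitem[FS24]{FS24} O.~Fujino and H.~Sato, On non-projective complete toric varieties, arXiv:2412.02392.
\bibitem[FS26a]{FS26a} O.~Fujino and H.~Sato, Projectivization of complete toric threefolds and flip graphs of tetrahedralizations, arXiv:2612.36123.
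\bibitem[FS26b]{FS26b} O.~Fujino and H.~Sato, A disconnected flip graph for $31$ points in $\RR^4$ via toric fivefolds, arXiv:2612.36749.
\bibitem[Har77]{Har77} R.~Hartshorne, \emph{Algebraic geometry}, Graduate Texts in Mathematics 52, Springer, 1977.
\bibitem[HK00]{HK00} Y.~Hu and S.~Keel, Mori dream spaces and GIT, \emph{Michigan Math. J.} 48 (2000), 331--348.
\bibitem[HLX26]{HLX26} C.~Hacon, Y.~Li and L.~Xie, Fujiki class $\mathcal C$ varieties and a K\"ahler criterion, arXiv:2608.20588.
\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Mathematics 134, Cambridge University Press, 1998.
\bibitem[Kol91]{Kol91} J.~Koll\'ar, Flips, flops, minimal models, etc., in \emph{Surveys in differential geometry (Cambridge, MA, 1990)}, Lehigh Univ., 1991, 113--199.
\bibitem[Moi66]{Moi66} B.~Moishezon, On $n$-dimensional compact complex manifolds having $n$ algebraically independent meromorphic functions I--III, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 30 (1966).
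\bibitem[Ree58]{Ree58} D.~Rees, On a problem of Zariski, \emph{Illinois J. Math.} 2 (1958), 145--149.
\bibitem[Rob85]{Rob85} P.~Roberts, A prime ideal in a polynomial ring whose symbolic blow-up is not Noetherian, \emph{Proc. Amer. Math. Soc.} 94 (1985), 589--592.
\bibitem[Ros26]{Ros26} M.~Rossi, On a conjecture of Fujino and Sato, arXiv:2602.22947.
\bibitem[Sho97]{Sho97} V.~V.~Shokurov, Letters of a bi-rationalist I: A projectivity criterion, \emph{Contemp. Math.} 207 (1997), 143--152.
\bibitem[VP21]{VP21} D.~Villalobos-Paz, Moishezon spaces and projectivity criteria, arXiv:2105.14630.
\bibitem[Zar62]{Zar62} O.~Zariski, The theorem of Riemann--Roch for high multiples of an effective divisor on an algebraic surface, \emph{Ann. of Math.} 76 (1962), 560--615.
\end{thebibliography}}

\end{document}
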